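\documentclass[10pt,letterpaper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\newcommand{\hP}{\mathcal P}\newcommand{\hQ}{\mathcal Q}\newcommand{\U}{\mathcal U}
\newcommand{\K}{\mathcal K}\newcommand{\p}{\mathbf p}\newcommand{\q}{\mathbf q}
\newcommand{\e}{\mathbf e}\newcommand{\eps}{\varepsilon}\newcommand{\z}{\mathsf z}
\newcommand{\m}{\mathsf m}\newcommand{\Sh}{\mathsf S}\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}\newcommand{\UC}{\mathrm{UC}}
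\DeclareMathOperator{\Pf}{Pf}\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\title[Last passage percolation on a strip at finite time]{Transition probabilities for last passage percolation on a strip and the open KPZ fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Barraquand, Corwin and Yang found the stationary measure of geometric last passage percolation (LPP) on a diagonal strip. We determine the law of this model at finite time, from an arbitrary initial condition and for all boundary parameters. It is a contour integral of a Pfaffian indexed by Bethe roots, whose kernel is the Green function of a multi-layer Gibbs measure. For a strip of width $N$ and times of order $N^{3/2}$, we deduce convergence to a Markov process on $[0,1]$, the open KPZ fixed point, for all boundary parameters $u,v\in\RR$ and all upper semicontinuous initial data. We give its transition probabilities and prove that the predicted reweighted Brownian measure is stationary for it.
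\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Preface}
The main theorem of \cite{BCY} on geometric LPP on a strip identifies the stationary measure as a marginal of a two-layer Gibbs measure. It describes the spatial increments of the passage time after an infinite time. This paper computes the law of the passage times themselves at finite time, and then takes the scaling limit. Temporal fluctuations, the meaning of Gibbs measures with more layers, and the construction of the KPZ fixed point with boundaries were all raised as open directions in \cite[Sections 1.1, 1.5 and 1.7]{BCY}.

The stationary theory has since been developed much further. There are integral formulas \cite{Bar}, half-space limits \cite{BW,Ou}, and a short proof for the open KPZ equation \cite{SY}. The dynamics is understood in three other geometries: the line \cite{MQR}, the half-line \cite{Zh,DZ}, and the ring \cite{Pr16,BL,BLL,ACS}. On an interval, the physics literature provides Bethe equations and large-time cumulants \cite{LM,CN,BLD}, and late-time corrections to stationarity \cite{Pr24}. To our knowledge no finite-time formula suited to asymptotics, and no limit theorem at the relaxation time scale, was available. It is suggested in \cite{ACS} that the limit could be constructed, without formulas, by gluing half-space landscapes. Our route is different and uses no full-space or half-space limit theorem.

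\subsection{Geometric LPP on a strip}
\begin{definition}[The model]
Fix $N\ge2$, $a\in(0,1)$ and $c_1,c_2\in[0,1/a)$. The sites $(n,m)\in\ZZ^2$ with $m\le n\le m+N$ carry independent weights with $\PP(\omega=k)=(1-b)b^k$, $k\ge0$. Here $b=ac_1$ if $n=m$, $b=ac_2$ if $n=m+N$, and $b=a^2$ otherwise. Let $L(\p,\q)$ be the largest weight of an up-right path from $\p$ to $\q$ in the strip, endpoints included, or $-\infty$ if there is no such path. Let $\hP$ be a down-right path with vertices $\p_0,\dots,\p_N$, running from the left boundary to the right boundary. For $f\in(\ZZ\cup\{-\infty\})^{N+1}$ and $t\ge1$ put
\[
G_t(j)=\max_{0\le i\le N}\Big(f_i+L\big(\p_i+(1,1),\,\p_j+(t,t)\big)\Big),\qquad 0\le j\le N .
\]
\end{definition}
This is the model of \cite[Definition 1.1]{BCY}. An initial condition $G_0$ there corresponds to taking for $f_j$ the maximum of $G_0$ over the neighbours of $\p_j$ on $\hP$ that lie above it or to its right. The process can be restarted at time $t$ from $f^{(t)}$, where $f^{(t)}_j$ is the maximum of $G_t$ over $j$ and these same neighbours.

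\begin{definition}[Multi-layer partition function]
A \emph{layer} is a vector $x\in\ZZ^{N+1}$ that weakly increases along the horizontal edges of $\hP$ and weakly decreases along its vertical edges. Given a \emph{floor} $f$ and a \emph{ceiling} $g$ in $\ZZ^{N+1}$, consider layers $x_1,\dots,x_{2n}$ with $f<x_i\le g$ and
$\min(x_i(j-1),x_i(j))>\max(x_{i+1}(j-1),x_{i+1}(j))$ for all $i,j$. Let $Z_n(f,g)$ be the sum over these configurations of
\[
a^{\sum_{i,j}|x_i(j)-x_i(j-1)|}\prod_{l=1}^n c_1^{\,x_{2l-1}(0)-x_{2l}(0)-1}\,c_2^{\,x_{2l-1}(N)-x_{2l}(N)-1},
\]
and define the polynomial $Z(z;f,g)=1+\sum_{n\ge1}z^nZ_n(f,g)$.
\end{definition}
For $n=1$ the summand is the two-layer weight of \cite{BCY}, in the variables $\lambda_i=x_i+i$. Put
\begin{equation}\label{eq:Psi}
\Pi(w)=(1-aw)^N(1-c_1w)(1-c_2w),\qquad \Psi(w)=-\frac{(w-w^{-1})^2}{\Pi(w)\Pi(1/w)} .
\end{equation}
Suppose $c_1,c_2\notin\{0,1\}$. For all but finitely many $z\in\CC$, the equation $1+z\Psi(w)=0$ has $2N+4$ simple solutions, the \emph{Bethe roots}, and they form pairs $\{w,1/w\}$. A \emph{selection} $S$ contains one root from each pair. We set
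\begin{equation}\label{eq:eig}
\Lambda_S=\frac{\Pi(-1)}{\prod_{w\in S}(1+w)},\qquad \Xi_S=\frac{\Pi(a)}{\prod_{w\in S}(1-aw)} .
\end{equation}

\begin{theorem}\label{thm:exact}
Let $\hP$ be any down-right path, let $c_1,c_2\notin\{0,1\}$, and let $f,g\in\ZZ^{N+1}$ satisfy $\max f\le\min g$. There are coefficients $C_S(z)$, independent of $t$ and $k$, such that for all $k\ge0$ and $t\ge1$,
\begin{equation}\label{eq:main}
Z(z;f,g+k)=\sum_S C_S(z)\Lambda_S^k,\qquad
\PP(G_t\le g+k)=\oint\frac{dz}{2\pi\ii z}\sum_S C_S(z)\,\Lambda_S^k\,\Xi_S^t .
\end{equation}
The last sum is a Laurent polynomial in $z$, and the contour is a circle around $0$. For small $z$ this sum is given by the explicit Pfaffian formula \eqref{eq:pf}.
\end{theorem}
The probability is a polynomial in $c_1,c_2$, so the values $0$ and $1$ follow by continuity. If $t>N$ then $\min G_t\ge\max f$, so the condition on $f,g$ excludes only events of probability zero. The measure of \cite[Theorem 1.3]{BCY} is the $t\to\infty$ limit of the increments under the law \eqref{eq:main}.

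\subsection{The open KPZ fixed point}
Let $\UC$ be the set of upper semicontinuous functions $f:[0,1]\to[-\infty,\infty)$ with $f\not\equiv-\infty$. As in \cite{MQR}, $f^N\to f$ means that $\limsup f^N(s_N)\le f(s)$ whenever $s_N\to s$, and that for each $s$ we have $f^N(s_N)\to f(s)$ along some $s_N\to s$. We identify a vector indexed by $j$ with the function that takes these values at the points $j/N$ and equals $-\infty$ elsewhere.

Take for $\hP$ a \emph{zigzag}, whose edges are alternately horizontal and vertical. Fix $a\in(0,1)$ and $u,v\in\RR$, and scale
\begin{equation}\label{eq:scaling}
\m=\frac a{1-a},\quad \sigma^2=\frac{a}{(1-a)^2},\quad \eps=\frac1{\sigma\sqrt N},\quad c_1=e^{-\eps u},\quad c_2=e^{-\eps v},\quad t=\Big\lfloor \frac{\tau\sqrt a}{1+a}N^{3/2}\Big\rfloor .
\end{equation}
Write $h^N_\tau=\eps(G_t-2\m t)$. Let $\PP_\infty^{u,v}$ be the law of $B_1$ when two independent standard Brownian motions $B_1,B_2$ on $[0,1]$, started from $0$, are reweighted by
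\begin{equation}\label{eq:stat}
\exp\Big((u+v)\min_{[0,1]}(B_1-B_2)-v\big(B_1(1)-B_2(1)\big)\Big).
\end{equation}
By the Cameron--Martin theorem this is the measure of \cite[Section 1.5]{BCY}.

\begin{theorem}\label{thm:limit}
For every $u,v\in\RR$ there are probability kernels $(\mathbf P_\tau)_{\tau>0}$ on $\UC$, not depending on $a$, with the following properties.
\begin{enumerate}
\item If the initial conditions satisfy $\eps f^N\to f$ in $\UC$, then $h^N_\tau$ converges in law in $\UC$ to $\mathbf P_\tau(f,\cdot)$.
\item The map $(\tau,f)\mapsto\mathbf P_\tau(f,\cdot)$ is weakly continuous, and $\mathbf P_\tau\mathbf P_{\tau'}=\mathbf P_{\tau+\tau'}$. The process $\tau\mapsto h_\tau^N$ converges in finite-dimensional distributions to the Markov process with these transition kernels.
\item For bounded $f$ and continuous $g$, the probability $\mathbf P_\tau(f,\{h\le g\})$ is given by the Fredholm Pfaffian formula \eqref{eq:limit} when $u,v,u\pm v\neq0$, and by its entire extension in $(u,v)$ otherwise. For general $f$ it is the limit of the values for $\max(f,-C)$ as $C\to\infty$.
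\item If $h_0$ has law $\PP^{u,v}_\infty$, then so does $h_\tau-h_\tau(0)$ for every $\tau>0$.
\end{enumerate}
\end{theorem}
We call this Markov process the \emph{open KPZ fixed point}. We do not prove that $\PP_\infty^{u,v}$ is its only stationary measure, nor that its profiles are continuous for general initial data, nor tightness in the time variable. We also do not treat the log-gamma polymer.

\subsection{From Gibbs measures to dynamics}
The polynomial $Z$ is a matrix element of a transfer matrix $W$ that acts in the direction of the \emph{height}, on a space of dimension $2^{N+2}$. The local moves of \cite{BCY} lift to operators on this space, and one time step gives an operator $\U$ commuting with $W$. The key observation is that the distribution function of LPP is the constant term in $z$ of a matrix element of $W^k\U^t$. For fixed $z$ both operators are free-fermionic, so they can be diagonalized.

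Several ingredients have known sources. The layers form a variant of the free boundary Schur process \cite{BBNV}. The commutation relations are instances of the Yang--Baxter and reflection equations \cite{Sk}, and the diagonalization follows Kaufman's spinor method \cite{Ka}. The first identity in \eqref{eq:main} is an analogue of Day's formula for Toeplitz determinants \cite{Day}. An integral over one parameter of a sum over Bethe roots is the form of the answer found on the ring in \cite{Pr16,BL}. Encoding initial data by killed Brownian motion goes back to \cite{MQR}.

\subsection{Outline of the paper}
Section \ref{sec:ct} proves the constant term formula. Section \ref{sec:bethe} diagonalizes $W$ and $\U$ and proves Theorem \ref{thm:exact}. Section \ref{sec:limit} proves Theorem \ref{thm:limit}.

\subsection*{Notation}
$[z^n]$ extracts a coefficient. Constants $C,c>0$ may change from line to line, and $\asymp$ means equality up to such constants. The shift on sequences is $(\Sh\phi)(x)=\phi(x-1)$.

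\section{A constant term formula for LPP on a strip}\label{sec:ct}

\subsection{The transfer matrix}
Edge $j$ of $\hP$ joins the vertices $j-1$ and $j$. We add edges $0$ and $N+1$ for the two boundaries. Let $\mathcal H$ be the exterior algebra on $\theta_0,\dots,\theta_{N+1}$, with monomials written in increasing order. We say that edge $j$ is \emph{occupied} if $\theta_j$ is present. Auxiliary generators $\eta_0,\dots,\eta_N$ record the occupation of the vertices. Each edge has a \emph{gate}:
\begin{equation}\label{eq:gates}
\begin{array}{lllll}
j=0:&1\mapsto1+z\theta_0\eta_0,& &\theta_0\mapsto c_1\theta_0+\eta_0,&\\
j\text{ horizontal}:&1\mapsto1,&\eta_{j-1}\mapsto a\theta_j+\eta_j,&\theta_j\mapsto a\theta_j+\eta_j,&\eta_{j-1}\theta_j\mapsto0,\\
j\text{ vertical}:&1\mapsto1+a\theta_j\eta_j,&\eta_{j-1}\mapsto\eta_j,&\theta_j\mapsto a\theta_j,&\eta_{j-1}\theta_j\mapsto1,\\
j=N+1:&1\mapsto1,&\eta_N\mapsto\theta_j,&\theta_j\mapsto c_2\theta_j,&\eta_N\theta_j\mapsto1.
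\end{array}
\end{equation}
Applying the gates $0,1,\dots,N+1$ in turn defines the \emph{row} operator $W=W_\hP$ on $\mathcal H$. The gates preserve parity and act on adjacent generators, so no signs arise. Vertex $j$ is \emph{closed} in a row if $\eta_j$ is set to $0$ after gate $j$.

Write $|\varnothing\rangle=1$, and let $\langle\varnothing|$ take the constant term. Rows are indexed by $x\in\ZZ$ and applied in increasing order. For $f\le0$, let $|f\rangle$ be the result of applying the rows $\min f<x\le0$ to $|\varnothing\rangle$, with vertex $j$ closed when $x\le f_j$. For $g\ge0$, let $\langle g|$ apply the rows $1\le x\le\max g$, with vertex $j$ closed when $x>g_j$, and then $\langle\varnothing|$. We have
\begin{equation}\label{eq:Z}
\langle g|f\rangle=Z(z;f,g),\qquad\langle g+k|=\langle g|W^k\quad(k\ge0).
\end{equation}
Indeed, let vertex $j$ be occupied in row $x$ when some layer has $x_i(j)=x$. A bulk edge is then occupied between two rows when a layer crosses that level along it. Edge $0$ is occupied between the heights $x_{2l}(0)$ and $x_{2l-1}(0)$, and likewise for edge $N+1$. The gates give exactly the constraints and weights defining $Z$.

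\subsection{Local moves}
Vertex $j$ is a \emph{valley} if edge $j$ is vertical or $j=0$, and edge $j+1$ is horizontal or $j=N$. \emph{Peaks} are defined with horizontal and vertical exchanged. A \emph{move} replaces a valley $\p_j$ by the site $\p_j+(1,1)$, which is a peak of the new path $\hP'$. Let $b$ be the parameter of the weight at that site.

We attach to the move an operator $\Gamma$ acting on the edges $j,j+1$. Denote their occupation states by $[00],[11],[10],[01]$, and put $\e=[00]+b[11]$. The images of these four states under $\Gamma/(1-b)$ are
\begin{equation}\label{eq:Gamma}
\begin{array}{lllll}
\text{bulk}:&\e,&\e-[11],&[01],&[10];\\[2pt]
\text{left boundary}:&\e,&\frac{c_1}z(\e-[11]),&[10]+\frac az[01],&[10]+\frac{a-c_1}z[01].
\end{array}
\end{equation}
At the right boundary we use the mirror image of the second line, with $(c_1,z)$ replaced by $(c_2,1)$. Let $\delta_j$ be the $j$-th unit vector.

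\begin{lemma}\label{lem:local}
For a move at $j$ the following hold.
\begin{enumerate}
\item $\Gamma W_\hP=W_{\hP'}\Gamma$. This remains true if some vertices other than $j$ are closed.
\item If $f\le0$ and $f_j<0$, then $\Gamma|f\rangle_\hP=(1-b)|f^+\rangle_{\hP'}+b\,\Gamma|f+\delta_j\rangle_\hP$. Here $f^+$ is $f$ with $f_{j\pm1}$ replaced by $\max(f_{j\pm1},f_j)$.
\item If $g\ge0$ and $g_j>0$, then $\langle g|_{\hP'}\Gamma=(1-b)\langle g^-|_\hP+b\,\langle g-\delta_j|_{\hP'}\Gamma$. Here $g^-$ is $g$ with $g_{j\pm1}$ replaced by $\min(g_{j\pm1},g_j)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix the occupations $h,h'$ of the vertices $j-1,j+1$. Let $\mathcal A$ and $\mathcal B$ be the compositions of gates $j$ and $j+1$ before and after the move. By \eqref{eq:gates}, the images of $[00],[11],[10],[01]$ are as follows. The first four lines are for the bulk and the last two for the left boundary.
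{\small\[
\begin{array}{c|cccc|cccc}
&\multicolumn{4}{c|}{\mathcal A}&\multicolumn{4}{c}{\mathcal B}\\\hline
hh'=00&\e&b[11]&a[10]&a[01]&[00]&\e&a[10]&a[01]\\
hh'=01&a[10]&a[10]&0&[00]&a[01]&0&\e&0\\
hh'=10&a[01]&a[01]&[00]&0&a[10]&0&0&\e\\
hh'=11&[00]&[00]&0&0&\e&0&0&0\\\hline
h'=0&[00]+za[11]&b[11]&c_1[10]+a[01]&a[01]&[00]&\e&c_1[10]&a[01]+z[10]\\
h'=1&z[10]&c_1[10]&[00]&[00]&a[01]+z[10]&0&\e&0
\end{array}\]}%
The right boundary is the mirror image of the left one at $z=1$. Comparing with \eqref{eq:Gamma} gives $\Gamma\mathcal A=\mathcal B\Gamma$ in each line, which is (1).

Let $\iota$ be the indicator that the neighbouring vertices are empty, and let a superscript $\circ$ mean that vertex $j$ is closed. Then $\mathcal A^\circ[00]=\iota[00]$. So in the rows $x\le f_j$, for each of the three vectors in (2), the two edges and the neighbouring vertices stay empty, and the other edges evolve identically. In row $f_j+1$ we use $\mathcal B[11]=\iota\e$ to get
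\[
\Gamma\mathcal A[00]=(1-b)\mathcal B\e=(1-b)\mathcal B[00]+b\,\Gamma\mathcal A^\circ[00].
\]
Moving $\Gamma$ through the remaining rows by (1) proves (2).

For (3), let $[00]^*$ and $[11]^*$ be the coordinate functionals. Since $[00]^*\mathcal B^\circ=\iota[00]^*$, the rows $x>g_j$ contribute identically to the three terms. We have $[00]^*\Gamma=(1-b)([00]^*+\kappa[11]^*)$, with $\kappa=1$ in the bulk and $\kappa=c_1/z$ on the left. The table gives $\kappa[11]^*\mathcal A=b\iota([00]^*+\kappa[11]^*)$. Hence in row $g_j$,
\[
[00]^*\mathcal B\Gamma=[00]^*\Gamma\mathcal A=(1-b)[00]^*\mathcal A+b\,[00]^*\mathcal B^\circ\Gamma,
\]
and we conclude by (1) again.
\end{proof}

\subsection{The constant term}
Let $\hQ$ be a down-right path weakly above $\hP$, with vertices $\q_j$. Let $D$ be the set of sites strictly above $\hP$ and weakly below $\hQ$. Let $\U^{\hP,\hQ}$ be the product of the operators $\Gamma$ along a sequence of moves from $\hP$ to $\hQ$. Moves available at the same time act on disjoint edges, so the order does not matter. The floor evolves too: a move at $j$ adds the weight of the new site to $f_j$ and then replaces $f$ by $f^+$. Call $f'$ the resulting random floor on $\hQ$. When $\hQ=\hP+(t,t)$ we have $f'=f^{(t)}$.

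\begin{proposition}\label{prop:ct}
Let $f\le0\le g$, and let $E$ be the event that $f_i+L(\p_i+(1,1),\q_j)\le g_j$ for all $i,j$. Then
\[
\PP(E)=[z^0]\langle g|\,\U^{\hP,\hQ}|f\rangle .
\]
If $g$ is constant, then also $\EE\, Z_1(f',g)=[z^1]\langle g|\,\U^{\hP,\hQ}|f\rangle$.
\end{proposition}
\begin{proof}
We use induction on $|D|$ and then on $\sum_j(g_j-f_j)$. For the second claim we first translate heights so that $g\equiv0$, using \eqref{eq:Z} and Lemma \ref{lem:local}(1). If $D$ is empty, both claims are \eqref{eq:Z}.

Suppose that a valley $j$ of $\hP$ has $\p_j+(1,1)\in D$ and $f_j<0$. With probability $1-b$ the weight at that site is $0$, and the problem becomes the one for $(\hP',f^+)$. Otherwise the weight is $1$ plus a fresh geometric variable, and the problem becomes the one for $(\hP,f+\delta_j)$. So the left sides obey the recursion of Lemma \ref{lem:local}(2). In the same way, if a peak $\q_j\in D$ has $g_j>0$, then $\PP(E)$ obeys the recursion of Lemma \ref{lem:local}(3). No constraint is lost in these steps, because $f\le0\le g$.

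There remains the case where $D\ne\emptyset$, $f=0$ at all such valleys, and $g=0$ at all such peaks. Each site of $D$ lies on an up-right path from a minimal site of $D$ to a maximal one. So $E$ holds exactly when all weights in $D$ vanish, which has probability $\prod_D(1-b)$. If $g\equiv0$ then $Z_1(f',g)=0$, since some $f'_j\ge0$. The entries of $\U^{\hP,\hQ}$ are polynomials in $1/z$. It therefore suffices to prove
\begin{equation}\label{eq:terminal}
\langle g|\U^{\hP,\hQ}|f\rangle=\langle\varnothing|\U^{\hP,\hQ}|\varnothing\rangle,\qquad\quad
\langle\varnothing|\U^{\hP,\hQ}|\varnothing\rangle\big|_{z=\infty}=\prod_D(1-b).
\end{equation}

Call an edge \emph{active} if some factor of $\U^{\hP,\hQ}$ acts on it. Suppose an active edge is horizontal in $\hP$, or is edge $N+1$. The move at the nearest valley on its left adds a site of $D$, so that valley is closed in all rows $x\le0$. A horizontal or right boundary gate with empty input has empty output. Hence the edge and its endpoints are empty in all these rows. Vertical edges and edge $0$ are symmetric. The same argument from the top, with the peaks of $\hQ$, applies to the rows $x\ge1$. The inactive edges are common to $\hP$ and $\hQ$, so what remains is a configuration of layers that avoids some vertex $j$ at every height. Every layer visits every $j$, so this configuration is empty. This gives the first identity in \eqref{eq:terminal}.

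Now set $z=\infty$. By \eqref{eq:Gamma}, edge $0$ can never be emptied once it is occupied. So in any contributing term, every left boundary move is $[00]\to[00]$. A bulk move either keeps the occupations of its horizontal and its vertical edge, or creates both, or destroys both. Suppose some horizontal lattice edge is occupied, and take one in the leftmost possible column. No occupied vertical edge enters that column, since it would have been created further left together with a horizontal one. The occupation therefore travels up the column until it meets $\hQ$ or a left boundary move, and both are impossible. So no horizontal edge is occupied. Then no vertical edge is occupied, and edge $N+1$ stays empty. Only the empty term survives, and its weight is $\prod_D(1-b)$.
\end{proof}

Write $\U=\U^{\hP,\hP+(1,1)}$. It commutes with $W$, and for $f\le0\le g$ and $k\ge0$ we have shown that
\begin{equation}\label{eq:ct}
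\PP(G_t\le g+k)=[z^0]F(z),\qquad F(z):=\langle g|W^k\U^t|f\rangle .
\end{equation}

\section{Bethe roots and the Pfaffian formula}\label{sec:bethe}
In this section $c_1,c_2$ may be any complex numbers outside $\{0,\pm1,1/a\}$. We take $z\ne0$ such that the Bethe roots are simple.

\subsection{Linear relations}
Let $\partial_\theta$ denote the left derivative. For a gate $\mathsf G$, the identity
\begin{equation}\label{eq:inter}
\mathsf G\,(\alpha\eta_{j-1}+\beta\partial_{\eta_{j-1}}+p\theta_j+q\partial_{\theta_j})=(\alpha'\eta_j+\beta'\partial_{\eta_j}+p'\theta_j+q'\partial_{\theta_j})\,\mathsf G
\end{equation}
holds under the following conditions, as one checks on the monomials in \eqref{eq:gates}:
\begin{equation}\label{eq:rel}
\begin{array}{lllll}
j=0:&p'=c_1p+z\beta',&q=c_1q'+\beta',&\alpha'=p-zq';\\
j\text{ horizontal}:&p'=a\alpha',&q=\beta,&\alpha'=\alpha+p,&\beta=\beta'+aq';\\
j\text{ vertical}:&p'=a\beta,&q=-\alpha',&\alpha'=\alpha-aq',&\beta=\beta'+p;\\
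j=N+1:&p'=c_2p+\alpha,&q=c_2q'-\alpha,&\beta=p+q'.
\end{array}
\end{equation}
A \emph{field} $\Phi$ is a solution of \eqref{eq:rel} for every edge $j$ and every row $x$, where
\[
(\alpha,\beta)=(\alpha^+_{j-1},\beta^+_{j-1})(x),\quad(\alpha',\beta')=(\alpha^-_j,\beta^-_j)(x),\quad(p,q)=(p_j,q_j)(x-\tfrac12),\quad(p',q')=(p_j,q_j)(x+\tfrac12).
\]
Its \emph{defect} is $J=(J^\alpha,J^\beta)=(\alpha^+-\alpha^-,\beta^--\beta^+)$. At a half-integer level $y$ it defines the operator $\gamma_\Phi(y)=\sum_j(p_j(y)\theta_j+q_j(y)\partial_{\theta_j})$. If row $x$ has no defect, then \eqref{eq:inter} gives
\begin{equation}\label{eq:prop}
W\gamma_\Phi(x-\tfrac12)=\gamma_\Phi(x+\tfrac12)W .
\end{equation}
This also holds for a row with closed vertices, provided that at these vertices we require $\alpha^+=\beta^-=0$ instead of $J=0$.

Put $T_j=(1-a\Sh)^{-1}$ for a horizontal edge and $T_j=(1-a\Sh^{-1})^{-1}$ for a vertical one. Put $D_i=(1-c_i\Sh)(1-c_i\Sh^{-1})$. From arbitrary sequences $\alpha_j^-,\beta^+_{j-1}$ ($1\le j\le N$) and $\psi_1,\psi_2$ we obtain a field by setting
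\begin{equation}\label{eq:param}
\begin{gathered}
\alpha^+_{j-1}=T_j^{-1}\alpha^-_j,\qquad\beta_j^-=(T_j^\top)^{-1}\beta^+_{j-1},\\
\beta_0^-=D_1\psi_1,\qquad\alpha_0^-=z(\Sh-\Sh^{-1})\psi_1,\qquad\alpha_N^+=D_2\psi_2,\qquad\beta^+_N=(\Sh-\Sh^{-1})\psi_2 .
\end{gathered}
\end{equation}
In the bulk, $p$ and $q$ are read from \eqref{eq:rel}. On the left, $p_0(x+\frac12)=z(\psi_1(x)-c_1\psi_1(x+1))$ and $q_0(x-\frac12)=\psi_1(x)-c_1\psi_1(x-1)$. On the right the formulas are the same with $\psi_2,c_2$, except that $z$ is omitted and $q$ has the opposite sign.

Let $A_i(w)=(w^{-1}-w)/((1-c_iw)(1-c_i/w))$. For a Bethe root $w$ and $\p_j=(n,m)$, define the \emph{wave} $\Phi_w$ by $\alpha_j^\pm(x)=\alpha_j(w)w^x$ and $\beta_j^\pm(x)=\beta_j(w)w^x$, where
\begin{equation}\label{eq:wave}
\alpha_j(w)=\frac{(1-aw)^m}{(1-a/w)^n},\qquad\beta_j(w)=\frac{\big((1-aw)(1-a/w)\big)^j}{zA_1(w)}\,\alpha_j(w).
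\end{equation}
This has the form \eqref{eq:param} with $\psi_i$ proportional to $w^x$. Indeed, the only condition to check is $\beta_N(w)=A_2(w)\alpha_N(w)$, and this is the equation $1+z\Psi(w)=0$. Put $\gamma(w)=\gamma_{\Phi_w}(\frac12)$. By \eqref{eq:prop},
\begin{equation}\label{eq:Wgamma}
W\gamma(w)=w\,\gamma(w)W .
\end{equation}
The anticommutator $\{\gamma(w),\gamma(w')\}$ is a scalar, and by \eqref{eq:Wgamma} it vanishes unless $ww'=1$.

The quantity $\kappa=\beta_j(w)\alpha_j(1/w)=-\alpha_j(w)\beta_j(1/w)$ does not depend on $j$. By \eqref{eq:rel}, each bulk edge contributes $\kappa\big(\frac{aw}{1-aw}-\frac{a/w}{1-a/w}\big)$ to $\{\gamma(w),\gamma(1/w)\}$, and the two boundary edges contribute $\kappa wA_i'(w)/A_i(w)$. Therefore
\begin{equation}\label{eq:nu}
\nu(w):=\{\gamma(w),\gamma(1/w)\}=\beta_N(w)\,\alpha_N(1/w)\,\frac{w\Psi'(w)}{\Psi(w)}\neq0 .
\end{equation}
For a selection $S$, the operators $\gamma(w)$ and $\gamma(1/w)/\nu(w)$, $w\in S$, thus satisfy the canonical anticommutation relations. They span all linear combinations of the $\theta_j$ and $\partial_{\theta_j}$. The operators $n_w=\gamma(w)\gamma(1/w)/\nu(w)$ are commuting projections whose joint eigenspaces are one-dimensional.

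\subsection{Diagonalization}
\begin{proposition}\label{prop:diag}
Let $d(w)=(1-aw)/(1-a/w)$. For any selection $S$,
\[
W=\Lambda_S\prod_{w\in S}\big(1+(w-1)n_w\big),\qquad\U=\Xi_S\prod_{w\in S}\big(1+(d(w)-1)n_w\big).
\]
\end{proposition}
\begin{proof}
By \eqref{eq:Wgamma}, $W$ preserves the line annihilated by all $\gamma(1/w)$, $w\in S$. The $\gamma(w)$ generate $\mathcal H$ from this line, so the formula for $W$ holds up to a scalar. A diagonal entry of $W$ has all vertices empty, so $\operatorname{tr}W=\Pi(-1)$. This identifies the scalar and shows that $W$ is invertible.

By \eqref{eq:Gamma}, the even and odd blocks of each $\Gamma$ have the same determinant. It equals $-(1-b)^2$ times $1$ in the bulk, $c_1/z$ on the left, and $c_2$ on the right. Hence $\Gamma$ is a multiple of an element of $\mathrm{SL}_2\times\mathrm{SL}_2=\mathrm{Spin}_4$, and conjugation by $\Gamma$ preserves the span of the $\theta_j,\partial_{\theta_j}$. By Lemma \ref{lem:local}(1), $\Gamma\gamma_\hP(w)\Gamma^{-1}$ satisfies \eqref{eq:Wgamma} for $\hP'$, so it is a multiple of $\gamma_{\hP'}(w)$. The multiple is $1$: the move leaves one boundary edge untouched, and the coefficient $p$ on that edge is nonzero and the same for both paths. Translating $\hP$ by $(1,1)$ multiplies \eqref{eq:wave} by $d(w)$. So $\U\gamma(w)=d(w)\gamma(w)\U$, and the formula for $\U$ holds with some scalar $\epsilon\,\Xi_S$. Replacing $w$ by $1/w$ in $S$ multiplies both this scalar and $\Xi_S$ by $d(w)$, so $\epsilon$ does not depend on $S$.

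One time step has $N-1$ bulk moves and two boundary moves. Computing $\det\U$ in two ways gives, up to a root of unity of order dividing $2^{N+1}$,
\[
\epsilon^2\,\Xi_S^2\prod_{w\in S}d(w)=\frac{\Pi(a)^2}{(1-a^2)^2}\,\frac{c_1c_2}z .
\]
Next, comparing leading coefficients gives
\[
\Pi(y)\Pi(1/y)-z(y-y^{-1})^2=a^Nc_1c_2\prod_{w\in S}\frac{(1-wy)(1-w/y)}w .
\]
At $y=a$ this yields $\prod_S(1-aw)(1-a/w)=\pm z(1-a^2)^2/(c_1c_2)$. Combining these identities with \eqref{eq:eig}, we see that $\epsilon$ is a root of unity of bounded order. It is continuous in $z$ on a connected set, so it is constant.

As $z\to\infty$, $N$ roots tend to $0$, $N$ tend to $\infty$, and one pair tends to each of $\pm1$. So every nonzero eigenvalue of $\U|_{z=\infty}$ equals $\epsilon\,\Pi(a)/(1-a^2)$. By \eqref{eq:terminal}, $\langle\varnothing|\U^t|\varnothing\rangle|_{z=\infty}=(\Pi(a)/(1-a^2))^t$ for all $t$. Hence $\epsilon=1$.
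\end{proof}

\subsection{The Pfaffian}
Suppose that $f\le-10$ and $g\ge10$. Since $W$ is invertible, \eqref{eq:ct} extends to all $k\in\ZZ$ with $g+k\ge0$, so this is no loss of generality. We call the rows between $\max f$ and $\min g$ the \emph{gap}. Let $\one_j$ be the indicator of $(f_j,g_j]$, and let $\mathsf A_i$ be the matrix $\operatorname{sgn}(x-y)c_i^{|x-y|-1}$ on $(\min f,\max g]$. For $J$ supported in the gap, consider the system
\begin{equation}\label{eq:system}
\begin{aligned}
\alpha_0&=z\one_0\mathsf A_1\beta_0+J_0^\alpha,&\qquad\alpha_j&=\one_jT_j\alpha_{j-1}+J^\alpha_j,\\
\beta_N&=\one_N\mathsf A_2\alpha_N+J^\beta_N,&\beta_{j-1}&=\one_{j-1}T_j^\top\beta_j+J^\beta_{j-1}.
\end{aligned}
\end{equation}
Let $P_{j,i}=\one_jT_j\one_{j-1}\cdots T_{i+1}\one_i$ be the kernel of a single layer killed at the floor and the ceiling. Solving \eqref{eq:system} amounts to inverting $1-zP_{N,0}\mathsf A_1P_{N,0}^\top\mathsf A_2$. For small $z$ this is done by a Neumann series.

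Choose cutoffs $\chi_0,\dots,\chi_N$ that equal $0$ below and $1$ above a band of rows inside the gap. In the wave $\Phi_w$, multiply $\alpha_j^-$ and $\beta_j^+$ by $\chi_j$, $\psi_1$ by $\chi_0$, and $\psi_2$ by $\chi_N$. Let $\Phi_w^\chi$ be the field given by \eqref{eq:param}. Its defect $J_w$ is supported in the band, enlarged by one row on each side.

For two Bethe roots $w,w'$, choose the cutoffs so that the band of $J_w$ lies above that of $J_{w'}$. Let $(\alpha,\beta)$ solve \eqref{eq:system} with $J=J_w$, and define
\begin{equation}\label{eq:K}
K(w,w')=\sum_{j,x}\big(\alpha_jJ^\beta_{w',j}-\beta_jJ^\alpha_{w',j}\big)(x),\qquad
\K(w,w')=\begin{pmatrix}K(w,w')&\frac{K(w,1/w')}{\nu(w')}\\[4pt]-\frac{K(w',1/w)}{\nu(w)}&\frac{K(1/w,1/w')}{\nu(w)\nu(w')}\end{pmatrix}.
\end{equation}

\begin{theorem}\label{thm:pf}
For small $z$, the kernel $K$ does not depend on the cutoffs, and for any selection $S$,
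\begin{equation}\label{eq:pf}
F(z)=\Lambda_S^k\,\Xi_S^t\,Z(z;f,g)\sum_{I\subset S}\ \prod_{w\in I}\big(w^kd(w)^t-1\big)\ \Pf\big[\K(w,w')\big]_{w,w'\in I}.
\end{equation}
\end{theorem}
\begin{proof}
Extend the solution of \eqref{eq:system} to a field $U$ with $\alpha^+=\alpha$ and $\beta^-=\beta$, by solving \eqref{eq:rel} with $p=0$ below the lowest row and $q=0$ above the highest. Then \eqref{eq:system} says that $U$ has defect $J_w$ at open vertices, and that $\alpha^+=\beta^-=0$ at closed ones. Split $\gamma(w)=\gamma^-+\gamma^+$, where $\gamma^-$ and $\gamma^+$ are the operators at level $\frac12$ of the fields $\Phi_w^\chi-U$ and $U+\Phi_w-\Phi_w^\chi$.

Both fields have no defect in the gap. The first equals $-U$ below the band. Its operator at the bottom is a combination of derivatives, which kills $|\varnothing\rangle$. So $\gamma^-|f\rangle=0$ by \eqref{eq:prop}. The second field equals $U$ above the band, and in the same way $\langle g|\gamma^+=0$. Every $\gamma(w)$ splits like this. Moving $\gamma^-$ to the right repeatedly gives Wick's formula
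\[
\langle g|\gamma(w_1)\cdots\gamma(w_{2n})|f\rangle=\langle g|f\rangle\Pf\big[\{\gamma^-(w_i),\gamma(w_l)\}\big]_{i<l}.
\]

We claim that $\{\gamma^-(w),\gamma(w')\}=K(w,w')$. By \eqref{eq:inter}, each gate preserves anticommutators. Hence the anticommutator of two fields is the same at all levels not separated by a defect. Evaluate it at a level between the two bands, where it equals $-\{\gamma_U,\gamma_{\Phi^\chi_{w'}}\}$. This last expression vanishes below the band of $w'$. Across a row $x$ of that band, it changes by the jumps at the vertices, that is, by $\sum_j(\alpha_jJ^\beta_{w',j}-\beta_jJ^\alpha_{w',j})(x)$. Summing over $x$ proves the claim.

Since $\langle g|f\rangle\ne0$ for small $z$, it follows that $K(w,w')=\langle g|\gamma(w)\gamma(w')|f\rangle/\langle g|f\rangle$, which does not involve the cutoffs. It also follows that $\langle g|\prod_{w\in I}n_w|f\rangle=Z(z;f,g)\Pf[\K]_I$. Expanding the products in Proposition \ref{prop:diag} gives \eqref{eq:pf}.
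\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
Translate heights so that $f\le0\le g$. Let $C_S=\langle g|\prod_{w\in S}(1-n_w)|f\rangle$. Replacing $w$ by $1/w$ exchanges $n_w$ and $1-n_w$. So these products form a complete family of projections as $S$ varies. By Proposition \ref{prop:diag}, $W$ and $\U$ act on their ranges by $\Lambda_S$ and $\Xi_S$. Now \eqref{eq:main} follows from \eqref{eq:Z} and \eqref{eq:ct}.
\end{proof}

\section{The open KPZ fixed point}\label{sec:limit}

\subsection{The limiting formula}
Let $f\in\UC$ be bounded and let $g$ be continuous. After adding constants, which only changes $r$ below, we may assume $f\le-5$ and $g\ge5$. Let $(u,v)$ range over a compact subset $\mathcal T\subset\CC^2$ on which $u,v,u\pm v\ne0$. Define
\[
\Psi_\infty(\zeta)=\frac{-4\zeta^2e^{\zeta^2}}{(u^2-\zeta^2)(v^2-\zeta^2)} .
\]
Fix a large $\rho$ and a small $\delta$ such that the discs of radius $\delta$ around $\pm u,\pm v$ are disjoint, avoid $0$, and lie in $|\re\zeta|<\rho$. Let $\Omega$ be the strip $|\re\zeta|\le\rho$ with these discs removed. Let $\mathcal C$ consist of the line $\re\zeta=\rho$, oriented downwards, and the positively oriented circles around $u$ and $v$. For small $\z$, the function $1+\z\Psi_\infty$ has one zero in each disc. Let $S$ consist of the two \emph{special} zeros, near $u$ and $v$, and the \emph{far} zeros, those with $\re\zeta>\rho$.

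For independent Brownian motions $B_i$ started from $X_i$, put
\[
\mathcal Z(\z;f,g)=\sum_{n\ge0}\z^n\int_{\RR^{2n}}dX\ \EE\Big[\one_{g>B_1>\dots>B_{2n}>f}\prod_{l=1}^ne^{-u(B_{2l-1}-B_{2l})(0)-v(B_{2l-1}-B_{2l})(1)}\Big].
\]
Let $P_{s,s'}$ be the heat kernel from time $s'$ to time $s$, killed on leaving the region between $f$ and $g$. Let $\mathsf A_u$ have kernel $\operatorname{sgn}(X-Y)e^{-u|X-Y|}$. Take a smooth step $\chi(X)$ rising from $0$ to $1$ inside $(-5,5)$, and put $\xi=\zeta\chi'-\frac12\chi''$. Define the following measures in $s\in[0,1]$, with values in functions of $X$:
\begin{equation}\label{eq:J}
\begin{aligned}
J^\alpha_\zeta&=e^{\zeta^2s/2-\zeta X}\Big(\xi\,ds+\frac{\chi'}\zeta\delta_0+\frac{2\xi}{v^2-\zeta^2}\delta_1\Big),\\
J^\beta_\zeta&=\frac{2\zeta\,e^{\zeta^2(2-s)/2-\zeta X}}{v^2-\zeta^2}\Big(\xi\,ds+\frac{2\xi}{u^2-\zeta^2}\delta_0+\frac{\chi'}\zeta\delta_1\Big).
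\end{aligned}
\end{equation}
Solve by a Neumann series
\[
\alpha(s)=\z P_{s,0}\mathsf A_u\beta(0)+\int_{[0,s]}P_{s,s'}J_\zeta^\alpha(ds'),\qquad
\beta(s)=P_{1,s}^\top\mathsf A_v\alpha(1)+\int_{[s,1]}P^\top_{s',s}J^\beta_\zeta(ds').
\]
With the step for $\zeta$ placed above the step for $\zeta'$, set
\[
K(\zeta,\zeta')=\iint\big(\alpha J^\beta_{\zeta'}-\beta J^\alpha_{\zeta'}\big)\,dX,\qquad\nu(\zeta)=-\frac{2\zeta e^{\zeta^2}}{v^2-\zeta^2}\,\frac{\Psi_\infty'(\zeta)}{\Psi_\infty(\zeta)} .
\]
Define $\K$ by \eqref{eq:K}, with $-\zeta$ in place of $1/w$. The formula of Theorem \ref{thm:limit}(3) is
\begin{multline}\label{eq:limit}
\mathbf P_\tau(f,\{h\le g+r\})=\oint_{|\z|=R}\frac{d\z}{2\pi\ii\z}\,\exp\Big(\frac1{4\pi\ii}\int_{\mathcal C}(\tau\zeta^2-r)\log\big(1+\z\Psi_\infty(\zeta)\big)\,d\zeta\Big)\\
\times\mathcal Z(\z;f,g)\sum_{\substack{I\subset S\\ I\text{ finite}}}\ \prod_{\zeta\in I}\big(e^{\tau\zeta^3/3-r\zeta}-1\big)\Pf[\K]_I ,
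\end{multline}
for any sufficiently small $R>0$. For $u,v>0$ the contour $\mathcal C$ can be moved to the imaginary axis. There $\Psi_\infty$ is the function that appears in the large-time cumulants predicted in \cite{BLD}.

\subsection{Estimates on the Bethe roots}
We change variables as follows:
\[
z=(1-a)^{2N}\eps^2\z,\qquad w=e^{-\eps\zeta},\qquad\lambda=\frac{4\sinh^2(\eps\zeta/2)}{\eps^2},\qquad\varrho=\frac{(1-aw)(1-a/w)}{(1-a)^2}=1-\frac\lambda N,
\]
with $|\im\zeta|\le\pi/\eps$. Let $\lambda_u,\lambda_v$ be the values of $\lambda$ at $\zeta=u,v$. Then $z\Psi(w)=\z\Psi_N(\zeta)$, where
\begin{equation}\label{eq:PsiN}
\Psi_N(\zeta)=-\frac{\lambda(4+\eps^2\lambda)\,\varrho^{-N}}{c_1c_2(\lambda_u-\lambda)(\lambda_v-\lambda)}\longrightarrow\Psi_\infty(\zeta)
\end{equation}
locally uniformly. Let $\kappa_3=a(1+a)/(1-a)^3$ and
\[
H(y)=\log\frac{1-ae^{-y}}{1-ae^y}-2\m y=\frac{\kappa_3}3y^3+O(y^5).
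\]
From now on $t$ and $k$ are any integers with $t\kappa_3\eps^3\to\tau>0$ and $r_N:=\eps(k-2\m t)\to r$. This includes the choice of $t$ in \eqref{eq:scaling}. Note that
\begin{equation}\label{eq:mult}
w^kd(w)^t=\exp\big(tH(\eps\zeta)-r_N\zeta\big).
\end{equation}

\begin{lemma}\label{lem:roots}
If $\rho$ is large, then for small $R$ and large $N$ the following hold uniformly on $\mathcal T$.
\begin{enumerate}
\item On $\Omega$ we have $|\Psi_N|\le C(1+|\zeta|)^{-6}$, with $C$ independent of $R$. For $0<|\z|\le R$ there is one Bethe root in each disc, and there are $N$ far roots.
\item For $|\z|=R$, the far roots satisfy $|\lambda|\asymp|\zeta|^2$, $|\zeta|\le C/\eps$, $\re\zeta\ge c|\zeta|$ and $|\varrho|^N\asymp|\zeta|^{-2}$.
\item These roots are simple, with $|\Psi_N'/\Psi_N|\ge c$, and at most $Cy^4$ of them have $|\zeta|\le y$.
\item They satisfy $\re\,tH(\eps\zeta)\le C-c|\zeta|^3$.
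\end{enumerate}
\end{lemma}
\begin{proof}
(1) On $\Omega$ we have $\re\varrho\ge1+(c(\im\zeta)^2-C)/N$, and the other factors in \eqref{eq:PsiN} have a bounded product. This gives the bound. Take $R$ so small that $|\z\Psi_N|<\frac12$ on $\Omega$. By the argument principle, $1+z\Psi$ has as many zeros as poles in each disc and in $|w|<e^{-\eps\rho}$.

(2) If $\re\zeta>\rho$ then $|\lambda|\ge\rho^2$. So at a far root, $|\varrho|^N\asymp R\,|4+\eps^2\lambda|/|\lambda|$, and this is at most $1$ for small $R$. Hence $\re\lambda\ge0$ and $|\lambda|\le2N$, and then $|\varrho|^N\asymp1/|\lambda|$, with constants depending on $R$. Moreover $\sinh(\eps\zeta/2)=\eps\sqrt\lambda/2$ lies in the compact sector $\{|\arg y|\le\pi/4,\ |y|\le\sigma\}$. On this sector $|\operatorname{arcsinh}y|\asymp\re\operatorname{arcsinh}y\asymp|y|$, which gives the remaining claims.

(3) By (2), $|\varrho|\to1$ uniformly over the far roots. Within distance $1$ of a root in the $\lambda$-plane, $\partial_\lambda\log\Psi_N=\varrho^{-1}+O(\rho^{-2})$. This is within $\frac12$ of a constant of modulus $1+o(1)$. So the root is simple. At any other point of this unit disc, $\log\Psi_N$ differs from its value at the root by a nonzero number of modulus less than $2\pi$. The roots are therefore $1$-separated in $\lambda$, which gives the count. Finally, $|d\lambda/d\zeta|^2=|\lambda(4+\eps^2\lambda)|\ge4\rho^2$.

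(4) From $|\varrho|^N\asymp1/|\lambda|$ we get $0\le\re\lambda\le|\lambda|^2/(2N)+\log|\lambda|+C$. Fix a small $y_0$. If $|\zeta|$ is large and $|\eps\zeta|\le y_0$, then $\arg\zeta$ is close to $\pm\pi/4$, and the expansion of $H$ proves the claim. For bounded $\zeta$ the claim is clear.

For $|\eps\zeta|\ge y_0$ we have $t\asymp|\zeta|^3$. By compactness it is then enough to show that $\re H<0$ when $|\varrho|=1$ and $|w|<1$. Put $|w|=e^{-y}$ with $y>0$, and $Y=|1-aw|^2/(1-a)^2$. Then $\re H=\log Y-2\m y$. Since $|w-a|^2=|1-aw|^2-(1-a^2)(1-|w|^2)$, the condition $|\varrho|=1$ reads
\[
Y-e^{-2y}Y^{-1}=(1+2\m)(1-e^{-2y}).
\]
The left side increases with $Y$. At $Y=e^{2\m y}$ it exceeds the right side, because $\sinh((1+2\m)y)>(1+2\m)\sinh y$. Hence $Y<e^{2\m y}$.
\end{proof}

\subsection{Convergence for bounded data}
\begin{proposition}\label{prop:conv}
Let $\eps f^N\le-5$ be uniformly bounded and converge to $f$ in $\UC$, and let $g_j^N=\lfloor g(j/N)/\eps\rfloor$. For small $R$, the function $F$ of \eqref{eq:ct} converges to the integrand of \eqref{eq:limit}, uniformly for $|\z|=R$ and $(u,v)\in\mathcal T$.
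\end{proposition}
\begin{proof}
It suffices to argue along convergent sequences of $(\z,u,v)$. We use \eqref{eq:pf}, with $S$ made of the two special and the $N$ far roots. By Hurwitz's theorem the roots in any bounded region converge to those of the limiting equation.

\emph{The scalar factor.} Let $\phi(w)=k\log(1+w)+t\log(1-aw)$. In the $w$-plane, $\mathcal C$ is positively oriented and encloses the zeros $S$ and the poles $a,c_1,c_2$ of $1+z\Psi$. The argument principle and an integration by parts give
\[
\Lambda_S^k\,\Xi_S^t=\exp\Big(\frac1{2\pi\ii}\oint_{\mathcal C}\log(1+z\Psi)\,d\phi\Big).
\]
The form under the integral is holomorphic on $\Omega$, because $\Psi(-1)=0$ cancels the pole of $d\phi$. The contour $\mathcal C$ and its image under $w\mapsto1/w$ together bound $\Omega$, and $\Psi$ is invariant under this map. So we may replace $\phi(w)$ by $\frac12(\phi(w)-\phi(1/w))=\frac12\log(w^kd(w)^t)$. On $\mathcal C$ we have $|t\eps H'(\eps\zeta)|\le C|\zeta|^2$. By \eqref{eq:mult}, Lemma \ref{lem:roots}(1) and dominated convergence, we obtain the exponential in \eqref{eq:limit}.

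\emph{The partition function.} Up to a factor $(1-a)^{-N}$, a layer has the law of a random walk with alternating geometric steps of variance $\sigma^2$. After scaling by $\eps$ it converges to Brownian motion. If a limiting path stays strictly above $f$, then the approximating walks eventually stay above $f^N$. If it lies strictly below $f$ somewhere, then they are eventually killed. Both facts follow from convergence in $\UC$. The borderline case has probability zero for almost every starting point, by Fubini's theorem. The same applies to the ceiling and to non-intersection. So each term of $Z(z;f^N,g^N)$ converges by Donsker's theorem. The $n$-th term is at most $(CR)^n/(2n)!$, so $Z\to\mathcal Z$.

\emph{The kernel.} Multiply $\alpha_j$ by $(1-a)^j$ and $\beta_j$ by $\eps(1-a)^{2N-j}$, and give each row the mass $\eps$. Then \eqref{eq:system} holds with $\z$, $\eps\mathsf A_i$ and the stochastic kernels $(1-a)T_j$. This multiplies $K$ and $\nu$ by a common constant, which does not change $\Pf[\K]_I$. Nor does the normalization of the waves, so we take $\alpha_0(w)=1$. The waves then converge to the exponential prefactors in \eqref{eq:J}, and \eqref{eq:nu} converges to $\nu(\zeta)$.

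Choose $\chi_j(x)=\chi(\eps(x-\mu_j))$. Here $\mu_0=0$, and $\mu_j-\mu_{j-1}$ equals $\m$ on horizontal edges and $-\m$ on vertical ones, so $\mu_j$ is bounded. For a horizontal edge $j$, with $X=\eps(x-\mu_{j-1})$, the defect $J^\alpha_{j-1}(x)$ for $j\ge2$ is the value of the wave $\alpha_j$ at $x$ times
\[
(1+\m)\big(\chi(X-\eps\m)-\chi(X)\big)-\frac\m w\big(\chi(X-\eps\m-\eps)-\chi(X)\big).
\]
Since $\eps^2\m(1+\m)=1/N$, this equals $N^{-1}(\zeta\chi'-\frac12\chi''+o(1))$ for bounded $\zeta$. It is $O((1+|\zeta|)/N)$ uniformly over the roots. The same expansion holds for vertical edges and for $J^\beta$. At the boundaries, $\eps^{-2}D_1$, $\eps^{-2}D_2$ and $\eps^{-1}(\Sh-\Sh^{-1})$ converge on smooth functions to $u^2-\partial_X^2$, $v^2-\partial_X^2$ and $-2\partial_X$. Their commutators with $\chi$ give the atoms in \eqref{eq:J}. So the defects converge to \eqref{eq:J}.

We work in $L^2$ of a bounded interval. There the $P_{j,i}$ are contractions, and $\eps\mathsf A_1,\eps\mathsf A_2$ converge in norm to $\mathsf A_u,\mathsf A_v$. Take $R\,\|\eps\mathsf A_1\|\|\eps\mathsf A_2\|\le\frac12$. The Neumann series then converges uniformly, and
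\begin{equation}\label{eq:Kbound}
|K(w,w')|\le C\sum_j\|J_{w,j}\|\sum_j\|J_{w',j}\| .
\end{equation}
In each term of the series, each end of a factor $P_{j,i}$ is either at $0$ or $N$, or is adjacent to a defect. Defects are supported in the gap, away from the floor and the ceiling. The Donsker argument above therefore shows that these factors, and their transposes, converge strongly. Hence $K$ converges.

\emph{The Pfaffian series.} Place the cutoffs for $w\in S$ in $[1,2]$ or $[3,4]$, and those for $1/w$ in $[-2,-1]$ or $[-4,-3]$. This is compatible with the order of the bands in every entry of $\K$. Along a zigzag, $|\alpha_j(w)|\asymp|\varrho|^{-j/2}$ at the far roots. So by Lemma \ref{lem:roots}(2),(3), the amplitudes of the waves and $1/\nu$ are bounded by powers of $|\zeta|$. On these bands, the factor $w^{\pm x}$ is at most $e^{-c|\zeta|}$. By \eqref{eq:Kbound}, every entry of $\K(w,w')$ is at most $Ce^{-c|\zeta|-c|\zeta'|}$. Hadamard's inequality gives
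\begin{equation}\label{eq:Had}
|\Pf[\K]_I|\le C^{|I|}\,|I|^{|I|/2}\prod_{\zeta\in I}e^{-c|\zeta|}.
\end{equation}
The factors \eqref{eq:mult} are bounded by Lemma \ref{lem:roots}(4), and they converge to $e^{\tau\zeta^3/3-r\zeta}$. Also $\sum_Se^{-c|\zeta|}$ converges uniformly in $N$, by Lemma \ref{lem:roots}(3). The sum over $I$ thus converges by dominated convergence.
\end{proof}

The constant term $[z^0]F$ is a polynomial in $c_1,c_2$, hence an entire function of $(u,v)$. Apply Proposition \ref{prop:conv} on the torus $\{|u|=R',\,|v|=2R'\}$ with $R'$ large, and use the maximum principle. This shows that $\PP(G_t\le g^N+k)$ converges for \emph{all} real $u,v$, to the entire extension of \eqref{eq:limit}. The limit is continuous in $r$, because it is the same for every sequence $r_N\to r$.

\subsection{Tightness of the maximum}
\begin{lemma}\label{lem:tight}
If $\eps f^N\to f$ in $\UC$, then the random variables $\max h^N_\tau$ are tight in $\RR$.
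\end{lemma}
\begin{proof}
The passage times increase with the initial condition and, stochastically, with $c_1$ and $c_2$. So for each tail we may change $u,v$ in the favourable direction, and assume that $u,v,u\pm v\neq0$.

\emph{Upper tail.} We may take $f\equiv-5$ and $g\equiv5$. Let $\rho>2(|u|+|v|+2\delta)+2$, and let $w_1,w_2$ be the special roots. The eigenvalues of $W$ are $\Lambda_S\prod_{w\in I}w$ for $I\subset S$; by continuity this holds on the whole disc $|\z|\le R$. The four eigenvalues with $I\subset\{w_1,w_2\}$ are distinct, and strictly larger in modulus than all others. So they and their spectral projections are analytic in this disc. The same is true of the corresponding eigenvalues $\Xi_S\prod_Id(w)$ of $\U$.

At $z=0$ we have $\Lambda_S=\Xi_S=1$, and $\langle g|W^k|f\rangle=1$ for all $k\ge0$. So at $z=0$ the coefficient in \eqref{eq:main} is $1$ for $I=\emptyset$ and $0$ for the other three. These four terms therefore contribute exactly $1$ to the contour integral.

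Their sum is \eqref{eq:pf} with $w^kd(w)^t$ replaced by $0$ at the far roots. For $r\ge0$, this factor is at most $Ce^{-\rho r}$ at the far roots. Its product over the special roots is at most $Ce^{(|u|+|v|+2\delta)r}$, and the same bound holds for either root alone. If $R$ is small, the limit of the scalar factor is at most $Ce^r$. By \eqref{eq:Had},
\[
\limsup_N\PP(\max h^N_\tau>5+r)\le Ce^{(1+|u|+|v|+2\delta-\rho)r},
\]
which tends to $0$ as $r\to\infty$.

\emph{Lower tail.} We may take $u,v>0$. After a shift, we may take $\eps f^N$ equal to $-5+O(\eps)$ at one vertex and equal to $-\infty$ elsewhere. For fixed $N$ this is the limit of floors that equal $-C'$ elsewhere, as $C'\to\infty$. Take $g\equiv5$ and $k=\lfloor2\m t\rfloor$.

We claim that $|F|\le C$ on a circle $|\z|=R$, with $C$ and $R$ independent of $C'$ and of large $N$. The floor enters the bounds of Proposition \ref{prop:conv} only through $\|\eps\mathsf A_i\|$ and $Z$. Since $c_i<1$, we have $\|\eps\mathsf A_i\|\le2\eps/(1-c_i)\le C$ on all of $\ell^2(\ZZ)$. Write $\widehat Z_1=(1-a)^{2N}\eps^2Z_1$. At the distinguished vertex each layer has $O(1/\eps)$ possible positions, and the boundary weights are at most $1$. So $\widehat Z_1\le C$. Since $Z_n\le Z_1^n$, the claim follows.

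By Cauchy's estimate and the second part of Proposition \ref{prop:ct}, $\EE\,\widehat Z_1(f^{(t)},g^N+k)\le C$. On the event $\max h^N_\tau\le-y$, at least $\lfloor y\rfloor$ disjoint bands of height $\lfloor1/\eps\rfloor$ fit between $f^{(t)}$ and the ceiling. By Donsker's theorem each band contributes at least $c$ to $\widehat Z_1$. Hence $\PP(\max h^N_\tau\le-y)\le C/y$ for $y\ge1$, uniformly in $C'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:limit}}
\emph{Parts (1) and (3).} Let $\eps f^N\to f$ in $\UC$. Replace $\eps f^N$ by $\max(\eps f^N,-C)$ at the lattice points. This replaces $h^N_\tau$ by $\max(h^N_\tau,\,h^{N,0}_\tau-C)$ up to $O(\eps)$, where $h^{N,0}$ starts from $0$. By Lemma \ref{lem:tight}, the probability of $\{h^N_\tau\le g+r\}$ changes by an amount that tends to $0$ as $C\to\infty$, uniformly in large $N$ and bounded $r$. So for every continuous $g$ this probability converges, and the limit is continuous in $r$.

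The space of upper semicontinuous functions with values in $[-\infty,\infty]$ is compact and metrizable, and $h\mapsto\max(h-g)$ is continuous on it. The events $\{h\le g\}$ form a $\pi$-system that generates its Borel sets. Hence all subsequential limits of the law of $h^N_\tau$ coincide. By Lemma \ref{lem:tight} the limit is supported on $\UC$. We call it $\mathbf P_\tau(f,\cdot)$. It does not depend on $a$, because \eqref{eq:limit} does not.

\emph{Part (2).} The convergence holds for every sequence $\eps f^N\to f$ and every $t$ with $t\kappa_3\eps^3\to\tau$. This implies that $\mathbf P_\tau(f,\cdot)$ is continuous in $(\tau,f)$. The process restarts from $f^{(t)}$, which lies between $G_t$ and the maximum of $G_t$ over neighbouring vertices. So $\eps(f^{(t)}-2\m t)$ has the same limit in $\UC$ as $h^N_\tau$. The Markov property and Skorokhod's representation now give the convergence of finite-dimensional distributions. In particular they give the Chapman--Kolmogorov equations.

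\emph{Part (4).} Let $L_1,L_2$ be independent walks along the zigzag, started from $0$. Their steps are geometric with parameter $a$, added on horizontal edges and subtracted on vertical ones. Let $\Delta\ge0$ be the maximum over the edges of $\hP$ of the larger value of $L_2$ on the edge minus the smaller value of $L_1$ on it. Let $\mu$ be the marginal on $L_1$ of the law of $(L_1,L_2)$ reweighted by
\begin{equation}\label{eq:weight}
(c_1c_2)^\Delta\, c_2^{\,L_1(N)-L_2(N)} .
\end{equation}
For $c_1c_2<1$ and any down-right path, \cite[Proposition 2.15 and Theorem 2.16]{BCY} state that the top marginal of the two-layer Gibbs measure, taken modulo translations, is finite and stationary for the increments of LPP. Summing over the distance between the two layers at vertex $0$ shows that this marginal is a multiple of $\mu$.

We remove the condition $c_1c_2<1$ by the argument used in \cite{BCY} for horizontal paths. Let $\mathbf U$ be the one-step transition kernel of the increments. The entries of $\mu$ and of $\mathbf U/(1-ac_1)$ are power series in $c_1$ with nonnegative coefficients. The identity $\mu/(1-ac_1)=\mu\,\mathbf U/(1-ac_1)$ holds for small $c_1$. It therefore holds coefficientwise, and so for all $c_1<1/a$.

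Under \eqref{eq:scaling}, the weight \eqref{eq:weight} converges to \eqref{eq:stat}, jointly with $(\eps L_1,\eps L_2)\to(B_1,B_2)$. By Doob's inequality, each exponential moment of $\eps\max|L_i|$ is bounded for large $N$. So $\mu$ is finite for large $N$ and the weights are uniformly integrable. Thus under the normalized $\mu$, the linear interpolation of $\eps L_1$ converges in $C[0,1]$ to $\PP_\infty^{u,v}$.

Start LPP from this law. By part (1) and Skorokhod's representation, $h^N_\tau$ converges in $\UC$ to $h_\tau$, where $h_0\sim\PP^{u,v}_\infty$. The increments $h^N_\tau-h^N_\tau(0)$ have the same law as at time $0$, and $\max h^N_\tau$ is tight. So the linear interpolation of $h^N_\tau$ is tight in $C[0,1]$, and it converges there to $h_\tau$. Therefore $h_\tau-h_\tau(0)$ has law $\PP^{u,v}_\infty$.\qed

\end{document}
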